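# Kostka-type positivity at every rational parameter, and the positivity conjecture for cylindric partitions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suzuki proved that, for an integer parameter $\kappa$, the spherical character of a tableau module of the rational Cherednik algebra is a level-restricted Kostka polynomial divided by $(q;q)_n$. We extend this to all positive rational $\kappa$. For $\kappa>1$ we give an explicit positive formula for every module in category $\mathcal O$. For every $\kappa$ and every isotypic component we determine the largest denominator $(q;q)_d$ for which positivity always holds. For rectangular diagrams we prove a stronger positivity theorem with arbitrary boundary. This last result settles the Corteel–Dousse–Uncu–Warnaar conjecture on cylindric partitions for all ranks, levels and profiles.

## 1. Introduction

### 1.1. Suzuki's theorem

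We work over $\mathbb C$. Write $\mathbb N=\mathbb Z_{\ge0}$, $(u;q)_n=\prod_{i=0}^{n-1}(1-uq^i)$ and $(q)_n=(q;q)_n$. Let $p_m$ and $e_m$ be the power sum and elementary symmetric functions.

Let $\kappa=s/r>0$ be in lowest terms with $s\ge2$, and put $t=1/\kappa$. (For $s=1$, category $\mathcal O$ is semisimple.) The rational Cherednik algebra $H_\kappa$ is generated by $\mathbb C[x_1,\dots,x_n]\rtimes\mathfrak S_n$ and $\mathbb C[y_1,\dots,y_n]\rtimes\mathfrak S_n$, with relations
$$[y_i,x_j]=-s_{ij}\quad(i\ne j),\qquad [y_i,x_i]=\kappa+\sum_{j\ne i}s_{ij}.$$
Its category $\mathcal O$ has standard modules $\Delta(\lambda)$ and irreducible modules $L(\lambda)$, for $\lambda\vdash n$. We grade modules by the generalized eigenvalues of $t(\sum x_iy_i+\sum_{i<j}s_{ij})$ and write $\operatorname{ch}$ for graded dimension. The lowest degree of $\Delta(\lambda)$ is $d_\lambda=t\sum_{u\in\lambda}\operatorname{ct}(u)$, where $\operatorname{ct}(i,j)=j-i$.

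Put $M^\nu=\operatorname{Hom}_{\mathfrak S_n}(S_\nu,M)$, $e_+M=M^{(n)}$ and $e_-M=M^{(1^n)}$. Call a partition $\lambda$ with $m$ rows *admissible* if $\lambda_1-\lambda_m\le s-m$.

By counting plane partitions on periodic diagrams, Suzuki [Su, Theorem 5.3] proved that for integer $\kappa=s$ and admissible $\lambda$,
$$\operatorname{ch}e_+L(\lambda)=\frac{q^{d_\lambda}}{(q)_n}\,\check K^{(s-m)}_{\lambda,(1^n)}(q).\tag{1}$$
Here $\check K^{(s-m)}_{\lambda,(1^n)}\in\mathbb N[q]$ is a level-restricted Kostka polynomial. For $\kappa$ neither integral nor generic, he computed only the single column $\lambda=(1^s)$.

The rectangles $(N^s)$ lead to cylindric partitions [GK]. Let $c=(c_i)_{i\in\mathbb Z/a}$ be nonnegative integers with sum $b\ge1$. A *cylindric partition* of rank $a$, level $b$ and profile $c$ is a tuple of partitions $(\pi^{(i)})_{i\in\mathbb Z/a}$ with $\pi^{(i)}_j\ge\pi^{(i+1)}_{j+c_i}$. Let $C_{c,N}(q)$ count, by size, those whose parts are at most $N$. As explained in §2, for $\lambda=(N^s)$ and rank $s$,
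$$\begin{aligned}\operatorname{ch}e_+L(\lambda)&=q^{d_\lambda+N\binom s2}\,C_{(r-s,0,\dots,0),N}\qquad(r>s),\\ \operatorname{ch}e_-L(\lambda)&=q^{d_\lambda+s\binom N2}\,C_{(r,0,\dots,0),N}.\end{aligned}\tag{2}$$
Other profiles correspond to other lower bounds on Suzuki's plane partitions.

Put $\ell=\gcd(a,b)$ and
$$Q_{N,c}(q)=(q^\ell;q^\ell)_N\sum_{j=0}^N\frac{(-1)^jq^{\binom j2}}{(q)_j}\,C_{c,N-j}(q).\tag{3}$$
By Euler's expansion of $(z;q)_\infty$, this is the series defined in [Wa, (2.4)]. Corteel, Dousse and Uncu [CDU, Conjecture 4.2] conjectured that $Q_{N,c}\in\mathbb N[q]$ when $a=3$ and $\ell=1$. Corteel and Warnaar [Wa, Conjecture 8.4] extended the conjecture to arbitrary rank.

### 1.2. The best previous results

* Characters of irreducible modules are known as alternating sums, through Kazhdan–Lusztig theory [Ro] and, for unitary modules, BGG resolutions [BNS]. For diagonalizable modules they are also known as infinite sums over tableaux [Su, FGM].
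* Losev [Lo, §2.3 and §3.1] proved that for $\kappa>1$, every $e_+M$ is free over the symmetric polynomials. His proof does not give the degrees of the generators. Etingof, Gorsky and Losev [EGL] proved that modules of minimal support are Cohen–Macaulay.
* Welsh proved that $Q_{N,c}$ is a polynomial and computed $Q_{N,c}(1)$ (unpublished; see [Wa]). Kurşungöz and Ömrüuzun Seyrek proved that $(q^a;q^a)_NC_{c,N}\in\mathbb N[q]$ (see [HLO, §1]).
* Positivity of $Q_{N,c}$ was known in some cases of small rank or level [CDU, Wa]. In September 2026, Huang, Lau and Ono [HLO, Corollary 1.3] proved it for one profile, the balanced one, for each coprime pair $1<a<b$.

### 1.3. New results

For $\mathbf i\in(\mathbb Z/s)^n$ put
$$\mathcal E(\mathbf i)=\sum_{j=1}^{n-1}(n-j)\,\{t(i_{j+1}-i_j)\},$$
where $\{\cdot\}$ is the fractional part. Let $\mathfrak S_{\mathbf i}$ be generated by the transpositions $(j,j+1)$ with $i_j=i_{j+1}$. Put $\operatorname{comaj}\sigma=\sum_{\sigma(j)>\sigma(j+1)}(n-j)$. For a standard tableau $T$, let $\mathbf i(T)$ list the contents of $1,\dots,n$ modulo $s$.

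For $M\in\mathcal O$, let $\chi_M(\mathbf i)$ be the dimension of the generalized Jucys–Murphy eigenspace with residue sequence $\mathbf i$ in the Hecke algebra module $\mathrm{KZ}(M)$.

**Theorem A.** *Let $\kappa=s/r>1$.*

*(a) For every $M\in\mathcal O$,*
$$\operatorname{ch}e_+M=\frac1{(q)_n}\sum_{\mathbf i}\frac{\chi_M(\mathbf i)}{|\mathfrak S_{\mathbf i}|}\sum_{\sigma\in\mathfrak S_{\mathbf i}}q^{\mathcal E(\mathbf i)+\operatorname{comaj}\sigma}.$$

*(b) If $\lambda$ is admissible with $m$ rows, then*
$$\operatorname{ch}e_+L(\lambda)=\frac1{(q)_n}\sum_Tq^{\mathcal E(\mathbf i(T))}.$$
*The sum is over standard tableaux of shape $\lambda$ with $T(m,j)<T(1,j+s-m)$ whenever both cells exist.*

The case $r=1$ of (b) is (1). As a nonintegral example, $\kappa=5/2$ gives $\operatorname{ch}e_+L(4,1)=(q^3+q^5+q^6)/(q)_5$.

**Theorem B.** *Let $\kappa=s/r>0$ and $\nu\vdash n$. Put*
$$j(\nu)=\max\{j\ge0:\nu'_1+\dots+\nu'_{rj}\ge sj\},\qquad d=n-(s-1)j(\nu).$$
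*For every $M\in\mathcal O$, the module $M^\nu$ is free over $\mathbb C[p_1,\dots,p_d]$, possibly of infinite rank. Hence $(q)_d\operatorname{ch}M^\nu$ has nonnegative coefficients. There is an irreducible $M$ for which this nonnegativity fails whenever $d$ is replaced by a larger integer.*

In particular, a formula of the shape (1) with a nonnegative numerator exists for all $M^\nu$ exactly when $\nu'_1+\dots+\nu'_r<s$.

**Theorem C.** *For all $a,b\ge1$, every profile $c$ and every $N\ge0$, both $(q^\ell;q^\ell)_NC_{c,N}(q)$ and $Q_{N,c}(q)$ are polynomials with nonnegative integer coefficients.*

Theorem C needs no coprimality assumption. We prove it by realizing $Q_{N,c}$ as the graded rank of a free module. We do not obtain a combinatorial statistic for $Q_{N,c}$. The proof, in §§4–6, is independent of §§2–3.

## 2. Proof of Theorem A

We use Stanley's method of $P$-partitions, with a labelling that depends on $t$. Statistics related to $\mathcal E$ occur in nonunitary RSOS models [Na].

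Suppose $i_1=0$, and let $Z(\mathbf i)$ be the set of sequences $0\le z_1\le\dots\le z_n$ with $z_j\equiv ti_j\pmod{\mathbb Z}$. The coordinates $z_1\in\mathbb N$ and $z_{j+1}-z_j\in\{t(i_{j+1}-i_j)\}+\mathbb N$ vary independently. With $|z|=\sum z_j$, this gives
$$\sum_{z\in Z(\mathbf i)}q^{|z|}=\frac{q^{\mathcal E(\mathbf i)}}{(q)_n}.\tag{4}$$
A tie $z_j=z_{j+1}$ is possible only if $i_j=i_{j+1}$. Forbidding such a tie multiplies (4) by $q^{n-j}$.

**Part (a).** The functor KZ is exact and sends $\Delta(\lambda)$ to a module with the composition factors of the corresponding Specht module [GGOR, §§5–6]. We normalize the Hecke generators accordingly, so that
$$\chi_{\Delta(\lambda)}(\mathbf i)=\#\{T\text{ standard of shape }\lambda:\mathbf i(T)=\mathbf i\}.$$
Both sides of (a) are additive in $M$, so we may take $M=\Delta(\lambda)$. Then
$$\operatorname{ch}e_+\Delta(\lambda)=q^{d_\lambda}s_\lambda(1,q,q^2,\dots)=\sum_{\mathfrak p}q^{d_\lambda+|\mathfrak p|},$$
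where $\mathfrak p:\lambda\to\mathbb N$ increases weakly along rows and strictly down columns.

Put $z=\mathfrak p+t\cdot\operatorname{ct}$. Since $0<t<1$, neighbouring cells never have equal $z$. The conditions on $\mathfrak p$ say exactly that $z$ is nonnegative and increases along rows and columns.

Sorting the cells by $z$ gives a standard tableau $T$ and an element of $Z(\mathbf i(T))$. Conversely, every such pair comes from some $\mathfrak p$. There are $|\operatorname{Stab}z|$ ways to sort, so
$$\operatorname{ch}e_+\Delta(\lambda)=\sum_T\sum_{z\in Z(\mathbf i(T))}\frac{q^{|z|}}{|\operatorname{Stab}z|}.$$
For $z\in Z(\mathbf i)$, exactly $|\mathfrak S_{\mathbf i}|/|\operatorname{Stab}z|$ elements of $\mathfrak S_{\mathbf i}$ have no descent at a tie of $z$. Substitute this count, and for each $\sigma$ apply (4) with ties forbidden at the descents of $\sigma$. This proves (a).

**Part (b).** For admissible $\lambda$, the set $\Theta=\lambda+\mathbb Z(m,m-s)$ is an infinite skew diagram. Consider maps $\mathfrak p:\Theta\to\mathbb Z$ that are nonnegative on $\lambda$, increase weakly along rows and columns, and satisfy
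$$\mathfrak p(u+(m,m-s))=\mathfrak p(u)+r.$$
For every $\kappa=s/r>0$, [Su, Corollary 5.2] gives
$$\operatorname{ch}e_\pm L(\lambda)=q^{d_\lambda}\sum_{\mathfrak p}q^{\sum_{u\in\lambda}\mathfrak p(u)},\tag{5}$$
where $\mathfrak p$ is column strict for $e_+$ and row strict for $e_-$. Suzuki uses the period $(-m,\kappa-m)$. His inequalities relate only cells whose contents differ by an integer, so only every $r$-th translate matters. Stacking those translates gives $\Theta$.

Now let $t<1$. The function $z=\mathfrak p+t\cdot\operatorname{ct}$ is periodic, and $\mathfrak p$ is column strict exactly when $z$ increases along the rows and columns of $\Theta$.

If $z(u)=z(u')$, then the contents of $u$ and $u'$ agree modulo $s$, so a translate of $u'$ lies on the diagonal of $u$. Since $z$ increases strictly along diagonals, $z$ is injective on $\lambda$. Sorting is therefore a bijection onto $\bigsqcup_TZ(\mathbf i(T))$, with $T$ as in (b). Apply (4). ∎

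**Derivation of (2).** For $\lambda=(N^s)$, each column in (5) satisfies $\mathfrak p(i+s,k)=\mathfrak p(i,k)+r$. Subtract $i-1$ in the column strict case and $k-1$ in the row strict case. Read upwards, the columns become the nested paths of §4.1, with $(a,b)=(s,r-s)$ and $(s,r)$ respectively, above a path that is constant on $\{1,\dots,s\}$.

## 3. Proof of Theorem B

We refine the duality argument of [EGL, §3.1], whose idea is credited there to Bezrukavnikov. Put $R=\mathbb C[x]^{\mathfrak S_n}$.

**Lemma 1.** *If $M\in\mathcal O$, then each $R[\mathfrak S_n]$-module $\operatorname{Ext}^i_R(M,R)$ underlies an object of $\mathcal O$.*

*Proof.* Projective objects of $\mathcal O$ are free over $\mathbb C[x]$ [GGOR]. It therefore suffices to give a functorial construction for $i=0$ and $M$ free over $\mathbb C[x]$. Since $\operatorname{Hom}_R(\mathbb C[x],R)\cong\mathbb C[x]\otimes\mathrm{sgn}$, we have
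$$\operatorname{Hom}_R(M,R)=\operatorname{Hom}_{\mathbb C[x]}(M,\mathbb C[x])\otimes\mathrm{sgn}.$$
Away from the diagonals, an $H_\kappa$-module is a flat equivariant connection $\nabla$, through $y_i=\kappa\nabla_i-\sum_{j\ne i}(x_i-x_j)^{-1}s_{ij}$. The dual connection, with the sign twist, gives
$$(y_if)(m)=\kappa\,\partial_i(f(m))-f(y_im)-\sum_{j\ne i}\frac{(1-s_{ij})\big(f(s_{ij}m)\big)}{x_i-x_j}.$$
This is a polynomial, so the dual of $M$ is an $H_\kappa$-module. It is graded and finitely generated over $\mathbb C[x]$, and $y_i$ lowers degrees. Hence it lies in $\mathcal O$. ∎

Let $Y_j\subset\operatorname{Spec}R$ consist of the multisets that contain $j$ disjoint groups of $s$ equal points. These varieties are irreducible and nested, and $Y_j$ has codimension $(s-1)j$. We use three known facts.

1. The supports of the irreducible objects of $\mathcal O$ are exactly the $Y_j$ with $0\le j\le n/s$ [BE, Example 3.25].
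2. Let $L$ be irreducible with support $Y_j$. Its completion at a general point of $Y_j$ is induced from $\mathfrak S_s^j$. The inducing module is the tensor product of a power series ring, on which $\mathfrak S_s^j$ acts trivially, and a nonzero finite-dimensional module over the Cherednik algebra of $\mathfrak S_s^j$ on its reflection representation [BE].
3. The Cherednik algebra of $\mathfrak S_s$ on its reflection representation has a unique irreducible finite-dimensional module $F$. As an $\mathfrak S_s$-module, $F^{\oplus r}\cong\mathrm{sgn}\otimes(\mathbb C^r)^{\otimes s}$ [BEG].

**Lemma 2.** *Let $L$ be irreducible with support $Y_j$. Then $L^\nu\ne0$ if and only if $j\le j(\nu)$. In that case $L^\nu$ has support $Y_j$.*

*Proof.* For $f\in R$, the operator $\operatorname{ad}f$ is locally nilpotent on $H_\kappa$. Hence the $f$-power torsion of $L$ is a submodule, and $f$ is nilpotent or injective on $L$. So every nonzero $R$-submodule of $L$ has support $Y_j$.

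By facts 2 and 3, $L^\nu\ne0$ exactly when $s_\nu$ occurs in
$$\Big(\sum_{k_1+\dots+k_r=s}e_{k_1}\cdots e_{k_r}\Big)^j\,e_1^{\,n-sj}.$$
The first factor is a sum of functions $e_\rho$, where $\rho\vdash sj$ has at most $rj$ parts. It includes the dominance-minimal such $\rho$, whose $rj$ entries differ by at most one. So it contains $s_\mu$ exactly when $\mu\vdash sj$ and $\mu_1\le rj$. By Pieri's rule, the condition on $\nu$ is $\nu'_1+\dots+\nu'_{rj}\ge sj$. The left side is concave in $j$, so this is equivalent to $j\le j(\nu)$. ∎

We will twice use the following observation. If $m_1,\dots,m_k>0$, then
$$\sum_{h=1}^km_hz_h^i=0\ \text{ for }1\le i\le k\quad\Longrightarrow\quad z_1=\dots=z_k=0.\tag{6}$$
To see this, group the equal nonzero $z_h$ and use the Vandermonde determinant. In particular, $p_1,\dots,p_{\dim Y_j}$ is a system of parameters on $Y_j$.

*Proof of Theorem B.* Let $P\supseteq(p_1,\dots,p_d)$ be a prime in the support of $M^\nu$, and let $i$ be the projective dimension of $M^\nu_P$. Then $P$ lies in the support of
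$$\operatorname{Ext}^i_R(M^\nu,R)=\operatorname{Ext}^i_R(M,R)^\nu.$$
By Lemmas 1 and 2, this support is $Y_j$ for some $j\le j(\nu)$. Since $R$ is regular, $\operatorname{codim}Y_j\ge i$. Since $d\le\dim Y_j$, the equations $p_1=\dots=p_d=0$ cut out a subset of codimension $d$ in $Y_j$. Hence $\operatorname{ht}P\ge i+d$.

The Auslander–Buchsbaum formula now gives $\operatorname{depth}M^\nu_P\ge d$ for every such $P$. Thus $p_1,\dots,p_d$ is a regular sequence on $M^\nu$. As the grading is bounded below, $M^\nu$ is free over $\mathbb C[p_1,\dots,p_d]$.

For sharpness, take $L$ irreducible with support $Y_{j(\nu)}$. Then $L^\nu$ is nonzero and has finite rank over $\mathbb C[p_1,\dots,p_d]$. For $d'>d$, the series $(q)_{d'}\operatorname{ch}L^\nu$ is a nonzero finite sum that vanishes at $q=1$. So it has a negative coefficient. ∎

## 4. Free modules spanned by cylindric partitions

We let symmetric functions act on cylindric partitions through Macdonald's difference operators. The resulting modules are multiplicative analogues of Suzuki's spherical modules. They are related to the resonant and plane partition modules of [FFJMM, FJMM], but we use no results from those papers. The letters $x,y,\lambda,\mu$ take new meanings from here on.

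### 4.1. Paths and chains

A *path* is a weakly decreasing sequence of integers $\lambda=(\lambda_i)_{i\in\mathbb Z}$ with $\lambda_{i+a}=\lambda_i-b$. Paths form a distributive lattice $\mathcal L$ under the componentwise order. Fix a path $\phi$ with $\phi_i-\phi_{i+1}=c_i$. Then $|\lambda|=\sum_{i=1}^a(\lambda_i-\phi_i)$ is a rank function on $\mathcal L$. The number of paths of a given rank is bounded.

A *chain* is a tuple $\boldsymbol\lambda=(\lambda^1\le\dots\le\lambda^N)$. Its degree is $|\boldsymbol\lambda|=\sum_k|\lambda^k|$. The rule
$$\lambda^k_i=\phi_i+\#\{j:\pi^{(i)}_j>N-k\}$$
is a bijection from the cylindric partitions counted by $C_{c,N}$ to the chains with $\lambda^1\ge\phi$. It takes size to degree.

The conjugate of a path is $\lambda'_j=\max\{i:\lambda_i\ge j\}$. Conjugation exchanges $a$ and $b$, and it preserves the order and differences of ranks.

Fix a transcendental $v\in\mathbb C$, a primitive $\ell$-th root of unity $\omega$, and integers $f,g$ with $fb-ga=\ell$. Put $\alpha=\omega^fv^{a/\ell}$ and $\beta=\omega^gv^{b/\ell}$. Then
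$$\beta^i=\alpha^j\iff(i,j)\in\mathbb Z(a,b),\qquad \alpha^\ell=v^a,\qquad\beta^\ell=v^b.\tag{7}$$

Let $\eta$ be an indeterminate. To any tuple $\boldsymbol\lambda\in\mathcal L^N$ attach the lists
$$y(\boldsymbol\lambda)=\big(\eta^k\beta^i\alpha^{\lambda^k_i}\big)_{1\le k\le N,\ i\in\mathbb Z/a},\qquad y'(\boldsymbol\lambda)=\big(\eta^k\alpha^j\beta^{(\lambda^k)'_j}\big)_{1\le k\le N,\ j\in\mathbb Z/b}.$$
The entries with a given $k$ form a *block*. Since $\lambda'_j=i$ exactly when $\lambda_{i+1}<j\le\lambda_i$, telescoping gives
$$(1-\alpha^{-m})\,p_m(y'(\boldsymbol\lambda))=(1-\beta^{-m})\,p_m(y(\boldsymbol\lambda)).\tag{8}$$
For a set $I$ of indices $(k,i)$, let $\boldsymbol\lambda\pm I$ be obtained by adding $\pm1$ to the corresponding entries, periodically.

### 4.2. Macdonald operators

For variables $y_1,\dots,y_n$, put $h(z)=(z-\beta)/(z-1)$ and
$$A_I(y)=\beta^{\binom{|I|}2}\prod_{i\in I,\,j\notin I}h(y_i/y_j),\qquad D(u)=\sum_I(-u)^{|I|}A_I(y)\,T_I,$$
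where $T_I$ multiplies $y_i$ by $\alpha$ for each $i\in I$.

For the moment treat $\alpha,\beta$ as independent. We use the following facts from [Ma, Chapter VI, §§3–5] about the Macdonald polynomials $P_\mu=P_\mu(\,\cdot\,;\alpha,\beta^{-1})$ in the ring $\Lambda$ of symmetric functions.

* $D(u)$ preserves symmetric polynomials and acts on $P_\mu$ by $\prod_{i=1}^n(1-u\alpha^{\mu_i}\beta^{i-1})$.
* The automorphism $\iota:p_m\mapsto\frac{1-\alpha^{-m}}{1-\beta^{-m}}p_m$ sends $P_\mu$ to a multiple of $P_{\mu'}(\,\cdot\,;\beta,\alpha^{-1})$.
* The Cauchy kernel
$$\Pi(y,z)=\exp\sum_{m\ge1}\frac{\zeta^m}m\,\frac{1-\beta^{-m}}{1-\alpha^m}\,p_m(y)p_m(z)$$
is a linear combination of the products $P_\mu(y)P_\mu(z)$.

By the first fact, $D(u)/(u;\beta)_n$ is induced by an operator $\widehat D(u)$ on $\Lambda$ that does not depend on $n$. Define $\widehat D'(u)=\iota^{-1}\circ\widehat D(u)|_{\alpha\leftrightarrow\beta}\circ\iota$. These two operators act on $P_\mu$ by
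$$\prod_{\xi}\frac{1-u\alpha\xi}{1-u\xi}\qquad\text{and}\qquad\prod_{\xi}\frac{1-u\beta\xi}{1-u\xi},$$
where $\xi=\beta^{i-1}\alpha^{j-1}$ runs over the cells $(i,j)$ of $\mu$. Hence all their coefficients commute, and
$$\widehat D(u)\widehat D'(\alpha u)=\widehat D(\beta u)\widehat D'(u),\qquad \widehat D_y(u)\Pi=\widehat D_z(u)\Pi.\tag{9}$$
The first identity is a Wronski relation of the kind studied in [NS].

In the monomial basis, the only denominators in these identities are monomials and factors $1-\alpha^m$ or $1-\beta^m$. They therefore hold at the values of §4.1, which we now restore.

### 4.3. The action on chains

Let $[\boldsymbol\lambda]$ be evaluation at $y(\boldsymbol\lambda)$ on $\Lambda\otimes\mathbb C(\eta)$. By (7), these are distinct characters, so they are linearly independent.

The entries of $y=y(\boldsymbol\lambda)$ are distinct. Within a block, $y_{k,i}=\beta y_{k,i'}$ holds exactly when $i'\equiv i-1$ and $\lambda^k_{i-1}=\lambda^k_i$. Thus the factors of $A_I(y^{\pm1})$ that lie within blocks are all nonzero exactly when $\boldsymbol\lambda\pm I\in\mathcal L^N$.

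The transpose of $(u;\beta)_{aN}\widehat D(u)$ therefore acts by
$$E(u)[\boldsymbol\lambda]=\sum_{I:\ \boldsymbol\lambda+I\in\mathcal L^N}(-u)^{|I|}A_I(y(\boldsymbol\lambda))\,[\boldsymbol\lambda+I].\tag{10}$$
By (8), the transpose $E'(u)$ of $(u;\alpha)_{bN}\widehat D'(u)$ is given by the same formula for the conjugate paths, with $\alpha$ and $\beta$ exchanged.

So $E$ and $E'$ are polynomials in $u$, of degrees at most $aN$ and $bN$, whose coefficients commute. Since $\beta^{aN}=\alpha^{bN}$, identity (9) gives
$$E(u)E'(\alpha u)=E(\beta u)E'(u).\tag{11}$$

We now specialize $\eta$ to $\alpha\beta$. Put $\tilde\lambda^k_i=\lambda^k_{i-k}+k$. After reindexing, the $k$-th block of $y(\boldsymbol\lambda)$ becomes $(\beta^i\alpha^{\tilde\lambda^k_i})_i$.

Write $\rho\ll\sigma$ if $\rho_i<\sigma_{i+1}$ for all $i$. This relation is transitive and implies $\rho\le\sigma$. A tuple $\boldsymbol\lambda$ is a chain exactly when $\tilde\lambda^1\ll\dots\ll\tilde\lambda^N$.

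**Lemma 3.** *The following hold at $\eta=\alpha\beta$.*

*(i) If $\boldsymbol\lambda$ is a chain, no ratio of entries from different blocks lies in $\{1,\beta,\beta^{-1}\}$. Hence $A_I(y(\boldsymbol\lambda)^{\pm1})$ is finite, and it is nonzero exactly when $\boldsymbol\lambda\pm I\in\mathcal L^N$.*

*(ii) If $\boldsymbol\lambda\in\mathcal L^N$ is not a chain but $\boldsymbol\lambda+I$ is, then the rational function $A_I(y(\boldsymbol\lambda))$ of $\eta$ vanishes.*

*Proof.* Take $k<l$ and put $\rho=\tilde\lambda^k$, $\sigma=\tilde\lambda^l$. For a chain we have $\rho_i<\sigma_{i+1}\le\sigma_i\le\sigma_{i-1}$. Together with (7), this proves (i).

In (ii) we have $\rho_i\le\sigma_{i+1}$ for all $i$. Put
$$Z=\{i\in\mathbb Z/a:\rho_i=\sigma_{i+1}\},\qquad Z'=\{i\in\mathbb Z/a:\rho_i=\sigma_i\}.$$
For $i\in Z$, the set $I$ must raise $\sigma_{i+1}$ and leave $\rho_i$ fixed. This gives a factor of $A_I$ with a simple zero. The factors between these two blocks have at most $|Z'|$ poles, all simple.

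If $i\in Z'$, then $\rho_i\le\sigma_{i+1}\le\sigma_i$ and $\rho_i\le\rho_{i-1}\le\sigma_i$ show that both $i$ and $i-1$ lie in $Z$. So $Z'\subseteq Z$. If $Z'=Z\ne\emptyset$, then both sets equal $\mathbb Z/a$. This would make $\sigma$ constant, which is impossible as $b\ge1$.

Thus each pair of blocks contributes a nonnegative order of vanishing, and a positive order if $Z\ne\emptyset$. Since $\boldsymbol\lambda$ is not a chain, $Z\ne\emptyset$ for some pair. ∎

By conjugation, Lemma 3 also applies to $E'$. Let $V_N$ be the graded complex vector space with basis $[\boldsymbol\lambda]$ indexed by all chains of length $N$. Define $E$ and $E'$ on $V_N$ by setting $\eta=\alpha\beta$ and discarding the terms that are not chains.

Consider a matrix entry, between two chains, of a product of two of the original operators. By Lemma 3, an intermediate tuple that is not a chain contributes a finite factor times a vanishing one. **Commutativity and (11) therefore hold on $V_N$.**

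We make $V_N$ a graded $\Lambda$-module by letting $\sum_m(-u)^me_m$ act as $E(u)$. For a path $\gamma$, the chains with $\lambda^1\ge\gamma$ span a subspace $V_N(\gamma)$ that is stable under $E$ and $E'$. We set $V_0(\gamma)=\mathbb C$. Then $\operatorname{ch}V_N(\phi)=C_{c,N}$.

Let $U=\mathbb C[x]$, with $E(u)=(ux;\beta)_a$ and $E'(u)=(ux;\alpha)_b$. These also satisfy (11). On tensor products we let $E$ act as $E\otimes E$, and $E'$ as $E'\otimes E'$.

### 4.4. Freeness

Put $\mathcal S_N=\mathbb C[p_\ell,p_{2\ell},\dots,p_{N\ell}]\subset\Lambda$.

**Lemma 4.** *Let $R_N$ be the graded commutative ring generated by the coefficients of two polynomials $E,E'$ of degrees $aN,bN$ and constant term $1$, subject to (11). Then $R_N$ is a finite module over $\mathcal S_N$, acting through $E$.*

*Proof.* It suffices to show that $p_\ell,\dots,p_{N\ell}$ vanish simultaneously only at the origin of $\operatorname{Spec}R_N$. At a common zero, let $X$ and $X'$ be the multisets of inverses of the roots of $E$ and $E'$. By (11),
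$$X\sqcup\alpha X'=\beta X\sqcup X'.$$
Draw an arrow $z\to\beta z$ for each $z\in X$, and an arrow $\alpha z\to z$ for each $z\in X'$. Every vertex has equal indegree and outdegree, so the arrows split into $k$ closed walks. By (7), the number of arrows from $X$ in each walk is a positive multiple of $a$. Hence $k\le N$.

Let $z_j\ne0$ be the $\ell$-th power of a vertex of the $j$-th walk. By (7),
$$p_{m\ell}(X)=\sum_{j=1}^kF_j(v^m)\,z_j^m,$$
where each $F_j$ is a nonzero Laurent polynomial with coefficients in $\mathbb N$.

Suppose $k>0$. The resultant of these $k$ forms, for $m=1,\dots,k$, is a Laurent polynomial in $v$ with integer coefficients. By (6) it is nonzero at $v=1$, so it is nonzero at our transcendental $v$. This forces all $z_j=0$, a contradiction. Hence $k=0$ and $E=E'=1$. ∎

**Proposition 5.** *For $0\le j\le N$ and every path $\gamma$, the module $V_{N-j}(\gamma)\otimes U^{\otimes j}$ is free of finite rank over $\mathcal S_N$.*

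*Proof.* We first show by induction on $N$ that $V_N(\gamma)$ is a finitely generated Cohen–Macaulay module of dimension $N$ over $\mathbb C[e_1,\dots,e_{aN}]$. The case $N=0$ is clear.

Up to a nonzero scalar, $e_{aN}$ adds $1$ to every entry of a chain. It is therefore injective, with image $V_N(\gamma+1)$. The cokernel has a basis of the chains with $\lambda^1\ge\gamma$ and $\lambda^1\not\ge\gamma+1$. Only finitely many paths $\lambda^1$ occur. The operators never lower $\lambda^1$, so the cokernel has a finite filtration in each quotient of which $\lambda^1$ is a fixed path $\rho$.

That quotient is isomorphic to $V_{N-1}(\rho)$, up to a shift of degree. Indeed, the coefficients (10) differ from those of $V_{N-1}(\rho)$ only by the factors that involve the first block. Raising $\lambda^k_i$ from $m$ to $m+1$ contributes such a factor $G(k,i,m)$. It depends only on $k,i,m$ and $\rho$, and it is finite and nonzero by Lemma 3(i). Rescaling each basis vector by
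$$\prod_{k=2}^N\ \prod_{i=1}^a\ \prod_{m=\rho_i}^{\lambda^k_i-1}G(k,i,m)$$
removes these factors.

By induction, the cokernel of $e_{aN}$ is finitely generated and Cohen–Macaulay of dimension $N-1$. Graded Nakayama and the injectivity of $e_{aN}$ complete the induction.

It follows that $V_{N-j}(\gamma)\otimes U^{\otimes j}$ is finitely generated and Cohen–Macaulay of dimension $N$ over $\mathbb C[e_1,\dots,e_{a(N-j)}]\otimes\mathbb C[x_1,\dots,x_j]$. This ring is finite over the subring generated by the coefficients of $E(u)\prod_i(ux_i;\beta)_a$, because that product equals $1$ only at the origin.

The module is therefore finite over $R_N$, and by Lemma 4 it is finite over $\mathcal S_N$. A finite graded Cohen–Macaulay module of dimension $N$ over a polynomial ring in $N$ variables is free. ∎

Taking $j=0$ and $\gamma=\phi$ proves the first assertion of Theorem C.

## 5. A branching map

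For $\boldsymbol\lambda\in\mathcal L^N$ and $\boldsymbol\mu\in\mathcal L^{N-1}$, write $\boldsymbol\mu\prec\boldsymbol\lambda$ if
$$\lambda^1\le\mu^1\le\lambda^2\le\dots\le\mu^{N-1}\le\lambda^N.$$
The next result is a cylindric analogue of the branching rule for Macdonald polynomials.

**Proposition 6.** *There are nonzero numbers $\psi(\boldsymbol\lambda,\boldsymbol\mu)$ such that*
$$\delta[\boldsymbol\lambda]=\sum_{\boldsymbol\mu\prec\boldsymbol\lambda}\psi(\boldsymbol\lambda,\boldsymbol\mu)\,[\boldsymbol\mu]\otimes x^{|\boldsymbol\lambda|-|\boldsymbol\mu|}$$
*defines a $\Lambda$-linear map $V_N(\gamma)\to V_{N-1}(\gamma)\otimes x^{|\gamma|}U$ for every $\gamma$.*

*Proof.* The sum is finite. It lies in the stated space because $|\boldsymbol\lambda|-|\boldsymbol\mu|\ge|\lambda^1|$.

*Step 1: a kernel identity.* By (8), $\Pi(y(\boldsymbol\lambda),y(\boldsymbol\mu)^{-1})$ is a polynomial in $\zeta$, for any tuples of paths. Its value at $\zeta=1$ is
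$$K(\boldsymbol\lambda,\boldsymbol\mu)=\prod_{z'\in y'(\boldsymbol\lambda)}\ \prod_{z\in y(\boldsymbol\mu)}\Big(1-\frac{z'}{\alpha z}\Big).$$
Put $\tau=\beta^{a(N-1)}$. For chains $\boldsymbol\lambda$ and $\boldsymbol\mu$, the second identity in (9) gives
$$\sum_I(-u)^{|I|}A_I(y(\boldsymbol\lambda))K(\boldsymbol\lambda+I,\boldsymbol\mu)=(u\tau;\beta)_a\sum_J(-u)^{|J|}A_J(y(\boldsymbol\mu)^{-1})K(\boldsymbol\lambda,\boldsymbol\mu-J).\tag{12}$$
By Lemma 3(i), only tuples of paths occur in these sums.

*Step 2: restriction to interlacing pairs.* Put $\rho=\tilde\lambda^k$ and $\sigma=\tilde\mu^l$. The factor of $K$ coming from these two blocks vanishes exactly when $\rho_{i+1}\le\sigma_i<\rho_i$ for some $i$.

So the factor is nonzero exactly when each $i$ satisfies $\rho_i\le\sigma_i$ or $\sigma_i<\rho_{i+1}$. The second alternative at $i$ excludes the first at $i+1$. By periodicity, the factor is nonzero exactly when
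$$\text{(L)}\quad\rho\le\sigma\qquad\text{or}\qquad\text{(R)}\quad\sigma\ll\rho.$$
Each nonzero value of $K$ thus has a *pattern*, which assigns L or R to every pair $(k,l)$. The relation $\boldsymbol\mu\prec\boldsymbol\lambda$ is equivalent to the pattern with L for $k\le l$ and R for $k>l$.

All nonzero terms of a given instance of (12) have the same pattern. To see this, let $\rho,\sigma$ refer to the original chains $\boldsymbol\lambda,\boldsymbol\mu$. A term of type L at $(k,l)$ forces $\rho_i\le\sigma_i$ for all $i$. A term of type R forces $\sigma_i\le\rho_{i+1}$ for all $i$. Together these would make $\rho$ constant.

Hence (12) remains true if we replace $K$ by zero on all pairs that do not interlace. Only chains then occur in it.

*Step 3: normalization.* Since $\alpha$ has infinite order, there is a function $w_0:\mathbb C^\times\to\mathbb C^\times$ such that
$$w_0(\alpha z)\,h(1/(\alpha z))=w_0(z)\,h(z)$$
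whenever both values of $h$ are finite and nonzero. The substitution $z\mapsto1/(\alpha z)$ shows that $w_0(1/z)$ has the same property.

Fix an ordering of the indices of $y=y(\boldsymbol\mu)$, and put $w(\boldsymbol\mu)=\prod_{i<j}w_0(y_i/y_j)$. If $\boldsymbol\mu$ and $\boldsymbol\mu-J$ are chains, Lemma 3(i) lets us compare factors pair by pair. This gives
$$w(\boldsymbol\mu)\,A_J(y(\boldsymbol\mu)^{-1})=w(\boldsymbol\mu-J)\,A_J(y(\boldsymbol\mu-J)).$$
Define
$$\psi(\boldsymbol\lambda,\boldsymbol\mu)=\tau^{|\boldsymbol\mu|-|\boldsymbol\lambda|}\,K(\boldsymbol\lambda,\boldsymbol\mu)\,w(\boldsymbol\mu).$$
In the restricted form of (12), replace $u$ by $ux/\tau$ and multiply by $w(\boldsymbol\mu)(x/\tau)^{|\boldsymbol\lambda|-|\boldsymbol\mu|}$. The result is the coefficient of $[\boldsymbol\mu]$ in
$$\delta E(u)[\boldsymbol\lambda]=\big(E(u)\otimes(ux;\beta)_a\big)\,\delta[\boldsymbol\lambda].$$
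This is the required linearity. ∎

**Proposition 7.** *The iterate $\delta^2:V_N\to V_{N-2}\otimes\mathbb C[x_1^{\pm1},x_2^{\pm1}]$ takes values symmetric in $x_1,x_2$.*

*Proof.* Let $\Phi$ be $\delta^2$ followed by antisymmetrization in $x_1,x_2$. It is $\Lambda$-linear. Every chain lies above a path $\gamma$ with $\gamma_1=\dots=\gamma_a$, so it suffices to show that $\Phi$ vanishes on $V_N(\gamma)$ for such $\gamma$.

Let $v_0=[\gamma,\dots,\gamma]$. Then $\delta^2v_0$ is a multiple of $[\gamma,\dots,\gamma]\otimes(x_1x_2)^{|\gamma|}$. Hence $\Phi$ kills $\Lambda v_0$. We show that $V_N(\gamma)/\Lambda v_0$ is small.

Encode a chain above $\gamma$ by the vector
$$(\lambda^N_1,\dots,\lambda^N_a,\ \lambda^{N-1}_1,\dots,\lambda^{N-1}_a,\ \dots,\ \lambda^1_a)-(\gamma_1,\dots,\gamma_1)\in\mathbb N^{aN}.$$
Call the chain *separated* if this vector is a partition. A partition $\pi$ with at most $aN$ parts encodes a chain exactly when, in each block of $a$ entries, the first and last entries differ by at most $b$. Deleting columns of $\pi$ preserves this condition.

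Take such a $\pi$ and consider $e_{\pi'_1}e_{\pi'_2}\cdots v_0$. By (10), every vector that occurs in it has partial sums at most those of $\pi$. The vector $\pi$ itself arises in only one way: each factor $e_{\pi'_j}$ must raise the first $\pi'_j$ coordinates. All the intermediate vectors then encode chains, so the coefficient of $\pi$ is nonzero by Lemma 3(i).

These elements of $\Lambda v_0$ are therefore linearly independent. In each degree, $\dim(V_N(\gamma)/\Lambda v_0)$ is at most the number of chains that are not separated.

Such a chain has $\lambda^{k+1}_a<\lambda^k_1$ for some $k$, and hence $0\le\lambda^{k+1}_i-\lambda^k_i<2b$ for all $i$. There are only $O(d^{N-1})$ such chains of degree at most $d$.

So the image of $\Phi$ has dimension $O(d^{N-1})$ in degrees at most $d$. By Proposition 5, it is a graded submodule of a free $\mathcal S_N$-module. A nonzero submodule would have growth of order $d^N$. Hence $\Phi=0$. ∎

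## 6. Proof of Theorem C

Write $W_N=V_N(\phi)$. By Proposition 7, applying $\delta$ and then exterior multiplication defines a complex of $\Lambda$-modules
$$W_N\to W_{N-1}\otimes U\to W_{N-2}\otimes\textstyle\bigwedge^2U\to\dots\to\bigwedge^NU\to0.\tag{13}$$

**Proposition 8.** *The complex (13) is exact at every term after the first.*

*Proof.* Let $B=\bigoplus_NW_N^*$ be the sum of the graded duals, with dual basis $X_{\boldsymbol\lambda}$. The coefficients of $\delta$ give operators
$$\theta_jX_{\boldsymbol\mu}=\sum_{\boldsymbol\lambda\succ\boldsymbol\mu,\ |\boldsymbol\lambda|-|\boldsymbol\mu|=j}\psi(\boldsymbol\lambda,\boldsymbol\mu)\,X_{\boldsymbol\lambda}\qquad(j\ge0).$$
They commute by Proposition 7. The dual of (13), summed over $N$, is their Koszul complex. It is finite-dimensional once $N$ and the degree are fixed. We show that it has no higher homology.

*Step 1: leading terms.* Put $\Omega(\boldsymbol\lambda)=\sum_k|\lambda^k|^2$. Suppose $\boldsymbol\mu\prec\boldsymbol\lambda$ and $j=|\boldsymbol\lambda|-|\boldsymbol\mu|$. Induction on $N$ gives
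$$\Omega(\boldsymbol\lambda)-\Omega(\boldsymbol\mu)-j^2=2\sum_{1\le k\le l<N}\big(|\mu^k|-|\lambda^k|\big)\big(|\lambda^{l+1}|-|\mu^l|\big)\ \ge0.$$
Equality holds exactly when, for some $k_0$, we have $\mu^k=\lambda^k$ for $k<k_0$ and $\mu^k=\lambda^{k+1}$ for $k\ge k_0$. This says that $\boldsymbol\lambda$ is obtained by inserting one path into $\boldsymbol\mu$.

Thus $\theta_j$ raises $\Omega$ by at least $j^2$. The part that raises it by exactly $j^2$ is
$$\bar\theta_jX_{\boldsymbol\mu}=\sum_{\rho}\psi(\boldsymbol\mu\cup\rho,\boldsymbol\mu)\,X_{\boldsymbol\mu\cup\rho}.$$
Here $\rho\ge\phi$ runs over the paths of rank $j$ that are comparable with every member of $\boldsymbol\mu$. Taking leading terms shows that the $\bar\theta_j$ commute.

Filter the Koszul complex by $\Omega$, giving the $j$-th exterior generator weight $j^2$. The associated graded complex is the Koszul complex of the $\bar\theta_j$, so it suffices to treat that complex.

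*Step 2: removing the coefficients.* Let $\widetilde X_{\boldsymbol\lambda}$ be the component of $\prod_k\bar\theta_{|\lambda^k|}X_\emptyset$ along $X_{\boldsymbol\lambda}$. Members of a chain that have equal rank are equal. So deleting a member of given rank from a chain has at most one possible result. Since $\psi$ is nonzero and the $\bar\theta_j$ commute, induction gives $\widetilde X_{\boldsymbol\lambda}\ne0$ and
$$\bar\theta_j\widetilde X_{\boldsymbol\mu}=\sum_\rho\widetilde X_{\boldsymbol\mu\cup\rho}.$$
In this basis, $B$ is the Stanley–Reisner ring of the poset $\{\rho\in\mathcal L:\rho\ge\phi\}$, and $\bar\theta_j$ is multiplication by the sum of the elements of rank $j$.

*Step 3: exactness.* The Stanley–Reisner ring of a finite distributive lattice is Cohen–Macaulay, and its rank sums form a regular sequence [Bj, Ga]. Apply this to the interval $[\phi,\phi+d]$, which contains every path $\rho\ge\phi$ of rank at most $d$. Its Koszul complex agrees with ours in degrees at most $d$. Since $d$ is arbitrary, our complex has no higher homology. ∎

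*Proof of Theorem C.* Let $Z_N$ be the kernel of the first map in (13). Since $\operatorname{ch}\bigwedge^jU=q^{\binom j2}/(q)_j$, Proposition 8 and (3) give
$$\operatorname{ch}Z_N=\sum_{j=0}^N\frac{(-1)^jq^{\binom j2}}{(q)_j}\,C_{c,N-j}(q)=\frac{Q_{N,c}(q)}{(q^\ell;q^\ell)_N}.$$

Each term of (13) is a direct summand of $W_{N-j}\otimes U^{\otimes j}$. By Proposition 5 it is a graded free $\mathcal S_N$-module of finite rank. The exact sequence therefore splits, starting from its right end. So $Z_N$ is a graded direct summand of $W_N$, and it too is free of finite rank. Consequently
$$Q_{N,c}(q)=\operatorname{ch}\big(Z_N/(p_\ell,p_{2\ell},\dots,p_{N\ell})Z_N\big)\in\mathbb N[q].$$
The assertion about $C_{c,N}$ was proved at the end of §4. ∎

**The value at $1$.** For completeness we recover Welsh's evaluation. Up to the shift $\lambda\mapsto\lambda+1$, which raises rank by $a$, there are $\binom{a+b-1}{a-1}$ paths. Hence $(1-q)C_{c,1}\to\varrho:=\frac1{a+b}\binom{a+b}a$ as $q\to1$.

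Paths whose ranks are far enough apart are comparable, so $(1-q)^NC_{c,N}\to\varrho^N/N!$. Formula (3) and the binomial theorem then give
$$Q_{N,c}(1)=\left(\frac{\ell}{a+b}\binom{a+b}{a}-\ell\right)^N.$$
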